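\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal Fully Dynamic Euclidean $k$-Center Clustering:\\ The Threshold Is $2/\sqrt e$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well $k$-center can be approximated, for every fixed $k$, on a fully dynamic point set in a Euclidean space of arbitrary dimension that is accessed through distance queries. The threshold is $2/\sqrt e\approx1.2131$. It is the same for oblivious adversaries, adaptive adversaries and deterministic algorithms.

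We give a deterministic $(2/\sqrt e+\eps)$-approximation with worst-case update time $O_{k,\eps}(d\log^2n\log\Delta)$, where $d$ is the dimension and $\Delta$ the aspect ratio. Conversely, estimating the optimal radius within $2/\sqrt e-\eps$ takes $n^{\Omega(\sqrt\eps)}$ distance queries per update, even with randomization against an oblivious adversary. For $k\ge2$ and high dimension, the best previous ratios were $2+\eps$ against oblivious adversaries and $4+\eps$ against adaptive ones. No constant ratio was known deterministically in polylogarithmic time, and in general metrics none exists.

The same constant is the threshold for one-pass streaming algorithms that read coordinates. For $k=1$ this closes the gap between $1.207$ and $1.22$ for the streaming minimum enclosing ball, left by Agarwal and Sharathkumar (2010) and Chan and Pathak (2011). Finally, we give a deterministic fully dynamic $(2+\eps)$-approximation whose update time is polynomial in $k$.
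\end{abstract}

\section{Introduction}

In the $k$-center problem, a point set $P$ is to be covered by $k$ balls whose largest radius is as small as possible. Greedy selection gives a $2$-approximation in every metric~\cite{Gon85}. In Euclidean space, ratios below $1.822$ are NP-hard when $k$ is part of the input~\cite{FG88}. For fixed $k$, however, a $(1+\eps)$-approximation takes linear time in any dimension~\cite{BHI02}.

In the \emph{fully dynamic} problem, points are inserted and deleted. After work of Chan, Guerqin and Sozio~\cite{CGS18}, Bateni, Esfandiari, Fichtenberger, Henzinger, Jayaram, Mirrokni and Wiese~\cite{BEF23} obtained a $(2+\eps)$-approximation with $\tilde O(k)$ update time against an \emph{oblivious} adversary, which fixes the updates in advance. They also proved that in general metrics a deterministic algorithm with polylogarithmic update time cannot estimate the optimal radius within $o(\log n/\log\log n)$, even for $k=1$.

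Much less is known about high-dimensional Euclidean space. There, hashing trades accuracy for speed~\cite{BEF23}. Against an \emph{adaptive} adversary, which reacts to the algorithm, the best ratio we are aware of is $4+\eps$~\cite{BGG25}. A ratio below $2$ was known only for $k=1$, where Chan and Pathak~\cite{CP14} achieve $1.22$ against an oblivious adversary. The only deterministic constant ratios we know of take time polynomial in $n$ or exponential in the dimension. This leads to the following question.

\begin{center}
\emph{What is the best ratio that can be maintained for Euclidean $k$-center\\ in polylogarithmic time, and does it depend on the adversary?}
\end{center}

\subsection{Our Contributions}

Throughout, $\theta:=2/\sqrt e$. We answer the question for every fixed $k$ in the distance-oracle model of~\cite{BEF23}: the best ratio is $\theta$, whatever the adversary. Table~\ref{tab} lists the results.

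\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Setting & Previous ratio & Our ratio & Our lower bound\\
\midrule
Dynamic, oblivious, $k=1$ & $1.22$~\cite{CP14} & $\theta+\eps$ & $\theta-\eps$\\
Dynamic, oblivious & $2+\eps$~\cite{CGS18,BEF23} & $\theta+\eps$ & $\theta-\eps$\\
Dynamic, adaptive & $4+\eps$~\cite{BGG25} & $\theta+\eps$ & $\theta-\eps$\\
Dynamic, deterministic & $O(\min\{k,\frac{\log n}{\log\log n}\})$~\cite{BEF23} & $\theta+\eps$ & $\theta-\eps$\\
\quad in time polynomial in $k$ & as above & $2+\eps$ & \\
Streaming, $k=1$ & $1.22$~\cite{AS15,CP14} & $\theta+\eps$ & $\theta-\eps$\\
Streaming & $1.8+\eps$~\cite{KA15} & $\theta+\eps$ & $\theta-\eps$\\
\bottomrule
\end{tabular}
\caption{High-dimensional Euclidean $k$-center. Our ratio $\theta+\eps$ needs resources exponential in $k$. The dynamic lower bounds count distance queries, and the streaming ones count bits.}\label{tab}
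\end{table}

\paragraph{An optimal deterministic algorithm.}
Let $n$ bound the number of active points, and let $\Delta$ be the aspect ratio.

\begin{theorem}\label{thm:main}
For all $k\ge1$ and $\eps\in(0,1)$, a deterministic fully dynamic algorithm maintains at most $k$ balls that cover $P\subset\R^d$ and have radius at most $(\theta+\eps)\OPT$. Its worst-case update time is $(2k)^{O(k/\eps^4)}\cdot d\log^2n\log\Delta$. The same ratio holds for the $k$-sum-of-radii objective, with $\eps/k$ in place of $\eps$ in the time bound.
\end{theorem}

The algorithm needs only pairwise distances. With a distance oracle, the factor $d$ disappears. By~\cite{FG88}, the dependence on $k$ cannot be polynomial at this ratio unless $\mathrm{P}=\mathrm{NP}$.

\paragraph{A matching lower bound.}
A number between $\OPT$ and $\alpha\OPT$ is an \emph{$\alpha$-estimate}. The radius maintained in Theorem~\ref{thm:main} is a $(\theta+\eps)$-estimate.

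\begin{theorem}\label{thm:lb}
Fix $k\ge1$ and $\eps\in(0,0.2)$. Consider a randomized algorithm with oracle access to Euclidean distances. Suppose that, against an oblivious adversary, it reports at each time a $(\theta-\eps)$-estimate with probability at least $2/3$. Then it makes $n^{\Omega(\sqrt\eps)}$ expected amortized queries per update, on instances whose aspect ratio depends only on $\eps$. The same holds for $k$-sum-of-radii.
\end{theorem}

This bound is unconditional, but it concerns distance queries. We prove no time lower bound for dynamic algorithms that read coordinates.

\paragraph{Streaming.}
For algorithms with small memory, the threshold holds with coordinates as well. Agarwal and Sharathkumar~\cite{AS15} showed that a one-pass algorithm for $k=1$ with space polynomial in $d$ cannot beat $(1+\sqrt2)/2\approx1.207$. Chan and Pathak~\cite{CP14} showed that the algorithm of~\cite{AS15} achieves $1.22$. The true value lies strictly in between.

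\begin{theorem}\label{thm:stream}
Fix $k\ge1$ and $\eps\in(0,0.2)$. On insertion-only streams in $\R^d$, a deterministic one-pass algorithm computes a $(\theta+\eps)$-approximation while storing $(2k)^{O(k/\eps^2)}\log\Delta$ points. For sufficiently large $d$, every one-pass algorithm that outputs a $(\theta-\eps)$-estimate with probability at least $2/3$ uses $\exp(\Omega(\eps^{5/2}d))$ bits.
\end{theorem}

\paragraph{Polynomial dependence on $k$.}
For large $k$ we match, deterministically and up to $\eps$, the ratio of the static greedy algorithm.

\begin{theorem}\label{thm:poly}
For all $k\ge1$ and $\eps\in(0,1)$, a deterministic fully dynamic algorithm maintains a $(2+\eps)$-approximation for $k$-center in $\R^d$ in amortized time $(2k)^{O(1/\eps^4)}\cdot d\log^2n\log\Delta$.
\end{theorem}

This also gives deterministic constant ratios in the $\ell_1$, Hamming and Jaccard metrics (Section~\ref{sec:poly}).

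\subsection{Technical Overview}

\paragraph{The constant.}
For one cluster we use the blurred ball cover of~\cite{AS15}. It keeps a few points and ignores each point that lies near one of their successive minimum enclosing balls $B(c_i,r_i)$. The output must contain all of these balls. The centers satisfy $\norm{c_i-c_j}^2\le|r_i^2-r_j^2|$, with equality when they move in mutually orthogonal steps. Kirszbraun's argument~\cite{Kir34} shows that orthogonal steps are the worst case. We solve that case exactly in $L^2[0,1]$, and the value is $2/\sqrt e$.

\paragraph{Removing randomness.}
With $k$ clusters, we take an uncovered point and branch on its cluster, as in the static algorithm of~\cite{BHI02}. Against an oblivious adversary a random point would do, since it is rarely deleted. We instead compute a small subset of the uncovered points that approximates their Gaussian kernel density, and branch on all of its elements. Every ball that holds many uncovered points is close to one of these elements. The element therefore stays useful after it has been deleted.

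For Theorem~\ref{thm:poly} we cannot afford to branch. We show that an approximate mode of the kernel density is nearly inside one of the balls, in \emph{every} good cover of most of the points. It can thus replace the random center in the algorithm of~\cite{CGS18}.

\paragraph{Lower bounds.}
The lower bound of~\cite{AS15} hides one point among many nearly orthogonal ones. We hide one point in each of many batches. The hidden point of a batch differs from the others only in directions that later batches introduce. The batches follow the orthogonal steps of the upper bound, so the two constants agree.

\subsection{Other Related Work}

In low doubling dimension, a deterministic $(2+\eps)$-approximation is known~\cite{GHL21}. In general metrics, constant ratios with constant recourse are known against oblivious~\cite{BCF25} and adaptive adversaries~\cite{GS26}. For $k$-sum-of-radii, \cite{BEF23} gives the ratio $13.008+\eps$ in general metrics against an oblivious adversary, in time polynomial in $k$.

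Lemma~\ref{lem:kernel} below is the known discrepancy method for kernel densities~\cite{Phi13,KL19}, and we include its proof for completeness. Approximate modes of kernel densities were studied in~\cite{LLM21}.

\section{Preliminaries}

We write $B(c,r)$ for a closed ball. A solution is a cover of the active set $P$ by at most $k$ balls with arbitrary centers. Its cost is the largest radius, or the sum of the radii for $k$-sum-of-radii. The optimal cost is $\OPT$.

As in~\cite{CGS18,BEF23}, we know bounds $r_{\min}$ and $r_{\max}$ on the nonzero distances, and $\Delta=r_{\max}/r_{\min}\ge2$. If $|P|\le k$, we output balls of radius zero. Otherwise the largest radius of an optimal solution lies in $[r_{\min}/2,r_{\max}]$. Times refer to a real RAM with square roots and exponentials.

In the \emph{oracle model}, the points lie in a Hilbert space, and the algorithm may query the distance between any two points inserted so far. Centers are reported as convex combinations of such points. For a convex combination $z=\sum_i\lambda_iy_i$ and any $x$,
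\begin{equation}\label{eq:var}
\sum_i\lambda_i\norm{y_i-x}^2=\norm{z-x}^2+\frac12\sum_{i,j}\lambda_i\lambda_j\norm{y_i-y_j}^2 .
\end{equation}
All centers below are convex combinations of $\mathrm{poly}(1/\gamma)$ points, where $\gamma$ is the accuracy parameter. By~\eqref{eq:var}, our dynamic algorithms therefore run in the oracle model too.

We use two standard facts.
\begin{itemize}
\item[(F1)] If $B(c,r)$ is the minimum enclosing ball of a finite set $S$, then $\max_{y\in S}\norm{y-x}^2\ge r^2+\norm{x-c}^2$ for all $x$. This follows from~\eqref{eq:var}, because $c$ is a convex combination of points of $S$ at distance $r$ from $c$.
\item[(F2)] If $z=\sum_i\lambda_iy_i$ is a convex combination and $\sigma^2=\sum_i\lambda_i\norm{y_i-z}^2$, then some average of $m$ of the $y_i$, with repetitions, is within $\sigma/\sqrt m$ of $z$. This follows by sampling independently from $\lambda$.
\end{itemize}

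\section{Enclosing a Growing Sequence of Balls}

\begin{lemma}\label{lem:helix}
Let $0\le r_1\le\dots\le r_t$, and suppose that $\norm{c_i-c_j}^2\le r_j^2-r_i^2$ for all $i<j$. Then some convex combination $z$ of the $c_i$ satisfies $\norm{z-c_i}+r_i\le\theta r_t$ for all $i$.
\end{lemma}

\begin{proof}
The case $r_t=0$ is trivial, so scale to $r_t=1$. Put $a=1/e$, so that $\theta=2\sqrt a$. In $L^2[0,1]$, let $g_s$ be the indicator function of $[0,s]$, and let $f(x)=\min\{1,\sqrt{a/x}\}$. Then $\norm f^2=a+a\ln(1/a)=2a$.

For $s\ge a$ we have $\ip f{g_s}=2\sqrt{as}-a$, and hence
\[
\norm{f-g_s}^2=4a-4\sqrt{as}+s=(\theta-\sqrt s)^2 .
\]
For $s<a$ we have $\norm{f-g_s}^2=2a-s=(\theta-\sqrt s)^2-2(\sqrt a-\sqrt s)^2$. So the functions $G_i=g_{r_i^2}$ satisfy
\[
\norm{f-G_i}\le\theta-r_i\qquad\text{and}\qquad\norm{G_i-G_j}^2=|r_i^2-r_j^2|\ge\norm{c_i-c_j}^2 .
\]

Let $z$ minimize $\max_i\big(\norm{z-c_i}^2-(\theta-r_i)^2\big)$, and let $\Phi$ be the minimum. By optimality, $z=\sum_i\lambda_ic_i$ for convex weights supported on the indices that attain the maximum. Applying~\eqref{eq:var} in both spaces gives
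\[
\sum_i\lambda_i\norm{z-c_i}^2
=\frac12\sum_{i,j}\lambda_i\lambda_j\norm{c_i-c_j}^2
\le\frac12\sum_{i,j}\lambda_i\lambda_j\norm{G_i-G_j}^2
\le\sum_i\lambda_i\norm{f-G_i}^2 .
\]
The last sum is at most $\sum_i\lambda_i(\theta-r_i)^2$. Hence $\Phi\le0$, which is the claim.
\end{proof}

Now fix a scale $R>0$ and an accuracy $\gamma\in(0,1]$.

\begin{definition}
Let $S=(y_1,\dots,y_t)$ be a possibly empty sequence of points, and let $B(c_i,r_i)$ be the minimum enclosing ball of $y_1,\dots,y_i$. The \emph{region} of $S$ is $Z(S)=\bigcup_iB(c_i,r_i+\gamma R)$, and its \emph{radius} is $r(S)=r_t$ (zero if $t=0$). We call $S$ a \emph{trace} if $r(S)\le2R$ and $y_{i+1}\notin Z(y_1,\dots,y_i)$ for all $i<t$.
\end{definition}

Note that $Z(S)$ contains the points of $S$ and only grows when a point is appended.

\begin{lemma}\label{lem:trace}
A trace has at most $T:=1+\lfloor16/\gamma^2\rfloor$ points. In time $2^{O(1/\gamma^3)}d$ we can compute $Z(S)$ and a ball $B(S)\supseteq Z(S)$ of radius at most $\theta\,r(S)+2\gamma R$.
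\end{lemma}

\begin{proof}
By (F1),
\begin{equation}\label{eq:pyth}
r_j^2\ge r_i^2+\norm{c_i-c_j}^2\qquad(i<j).
\end{equation}
If $\norm{c_{i+1}-c_i}\ge\gamma R/2$, then~\eqref{eq:pyth} gives $r_{i+1}^2\ge r_i^2+\gamma^2R^2/4$. Otherwise $r_{i+1}\ge\norm{y_{i+1}-c_{i+1}}>r_i+\gamma R/2$, which gives the same inequality. Since $r_t^2\le4R^2$, we get $t\le T$.

The enclosing balls can be found by trying all subsets of $S$. By~\eqref{eq:pyth}, Lemma~\ref{lem:helix} applies and gives a point $z$. The $c_i$ are pairwise within $2R$. By (F2), some average of $\lceil4/\gamma^2\rceil$ of them is within $\gamma R$ of $z$. We try all such averages $z'$ as the center of $B(S)$, and keep the one that minimizes $\max_i(\norm{z'-c_i}+r_i+\gamma R)$.
\end{proof}

\section{Fully Dynamic $k$-Center with Ratio $2/\sqrt e+\eps$}

\subsection{Deterministic Samples}

For $\beta>0$ and a finite multiset $X$, define
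\[
K(x,z)=e^{-\beta\norm{x-z}^2},\qquad F_X(z)=\frac1{|X|}\sum_{x\in X}K(x,z).
\]
The Gaussian kernel is positive semidefinite. So $K(x,z)=\ip{\phi(x)}{\phi(z)}$ for unit vectors $\phi(x)$ in some Hilbert space. To \emph{pad} a nonempty set $U$ means to duplicate some of its points, each at most once, so that the size becomes a power of two that is less than $2|U|$.

\begin{lemma}\label{lem:kernel}
Let $|X|$ be a power of two and $\eta\in(0,1)$. We can deterministically find a sub-multiset $Q\subseteq X$ of size $O(\eta^{-2})$ with $\sup_z|F_Q(z)-F_X(z)|\le\eta$, in time $O(|X|\eta^{-2}d\log^2(2|X|))$.
\end{lemma}

\begin{proof}
Let $s$ be the least power of two that is at least $16/\eta^2$. If $|X|\le s$, return $X$. Otherwise let $b$ be the least power of two that is at least $s\log_2^2|X|$. We halve the multiset repeatedly until it has $s$ elements.

To halve a multiset of size $M$, split it into blocks of size $\ell=\min\{M,b\}$, and split each block into pairs. Within a block, start with $w=0$ and process the pairs in turn. Name the current pair $(x,x')$ so that $\ip w{\phi(x)-\phi(x')}\le0$. Keep $x$, discard $x'$, and add $\phi(x)-\phi(x')$ to $w$. This uses $O(\ell^2)$ kernel values per block, so $O(|X|b)$ over all rounds.

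Each pair increases $\norm w^2$ by at most $2$, since $K\ge0$. Thus $\norm w\le\sqrt\ell$ at the end. The mean of $\phi$ over the block changes by $w/\ell$, so the overall mean moves by at most $1/\sqrt\ell$. The rounds with $\ell=b$ contribute at most $\log_2|X|/\sqrt b\le1/\sqrt s$. The others contribute at most $\sum_{i\ge1}(2^is)^{-1/2}<3/\sqrt s$. So the means of $\phi$ over $Q$ and over $X$ are within $\eta$. Take inner products with $\phi(z)$.
\end{proof}

\begin{lemma}\label{lem:net}
For a nonempty set $U$, we can find $Q\subseteq U$ of size at most $q=(2k)^{O(1/\gamma^2)}$, in time $O(|U|qd\log^2(2|U|))$, with the following property. If $\rho\le R$ and $B(o,\rho)$ contains at least $|U|/(2k)$ points of $U$, then $B(o,\rho+\gamma R)$ contains a point of $Q$.
\end{lemma}

\begin{proof}
Pad $U$ to $X$, and apply Lemma~\ref{lem:kernel} with $\beta=\ln(8k)/(\gamma R)^2$ and $\eta=e^{-\beta R^2}/(8k)$. The ball holds at least a $1/(4k)$ fraction of $X$. Therefore
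\[
F_Q(o)\ge\frac{e^{-\beta\rho^2}}{4k}-\eta\ge\frac{e^{-\beta\rho^2}}{8k}=e^{-\beta(\rho^2+\gamma^2R^2)} .
\]
So some $y\in Q$ has $\norm{y-o}^2\le\rho^2+\gamma^2R^2$.\end{proof}

\subsection{The Data Structure}

For a fixed $R$ we maintain a rooted tree. Each node has a fixed label $(S_1,\dots,S_k)$ consisting of $k$ traces, all empty at the root. The node stores its \emph{residual}
\[
U=P\setminus\big(Z(S_1)\cup\dots\cup Z(S_k)\big)
\]
in a balanced search tree keyed by point identifiers.

The children of a node are built from a \emph{snapshot} $U_0$, which is a recent value of $U$. If $U_0=\emptyset$, there are no children. Otherwise let $Q$ be the set that Lemma~\ref{lem:net} gives for $U_0$. For each $y\in Q$ and $j\in[k]$ such that appending $y$ to $S_j$ gives a trace, there is a child whose label is changed in this way. Each update to $U$ is passed on to the children whose residual it affects. A node has at most $kq$ children, and by Lemma~\ref{lem:trace} the depth is at most $kT$.

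We maintain the following invariant at every node.
\begin{equation}\label{eq:inv}
\text{If $U\neq\emptyset$, then $U_0\neq\emptyset$ and $|U\cap U_0|\ge|U_0|/2$.}
\end{equation}
For this we use global rebuilding~\cite{Ove83}. After an update that leaves $|U|\le20$, the node abandons any pending work and at once builds new children from $U_0=U$.

Whenever a new family of children comes into use and $u:=|U|\ge20$, an \emph{epoch} of $\lfloor u/10\rfloor$ updates to $U$ begins. During the epoch the node prepares the next family in the background. It copies the value that $U$ had at the start of the epoch, postponing changes to its search tree until the copy is done. It then computes $Q$, creates empty children, inserts the snapshot into them, and replays the updates of the epoch. This work is spread evenly over the epoch, and the new family comes into use when the epoch ends.

A snapshot of size $u\ge20$ is retired after at most $u/10+11u/100<u/2$ updates. A smaller snapshot is used only while it equals $U$. So~\eqref{eq:inv} holds.

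\subsection{Correctness of the Algorithm}

If a node has an empty residual, then its balls $B(S_1),\dots,B(S_k)$ cover $P$. Empty traces contribute no ball.

\begin{lemma}\label{lem:correct}
Suppose that the current set $P$ is covered by balls $B(o_j,\rho_j)$, $j\in[k]$, with all $\rho_j\le R$. Then some node has an empty residual and satisfies, for every $j$, that $B(S_j)$ has radius at most $\theta\rho_j+4\gamma R$.
\end{lemma}

\begin{proof}
Call a node \emph{faithful} if $S_j\subseteq B(o_j,\rho_j+\gamma R)$ for all $j$. The root is faithful.

Consider a faithful node with $U\ne\emptyset$. The $k$ balls cover $U\cap U_0$. By~\eqref{eq:inv}, some $B(o_j,\rho_j)$ contains at least $|U_0|/(2k)$ points of $U_0$. By Lemma~\ref{lem:net}, some $y\in Q$ lies in $B(o_j,\rho_j+\gamma R)$. This $y$ need not be active any more. It lies outside $Z(S_j)$ because $y\in U_0$. Appending it to $S_j$ gives radius at most $\rho_j+\gamma R\le2R$, so the result is a trace. Hence the node has a faithful child.

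The depth is bounded, so some faithful node has an empty residual. At that node $r(S_j)\le\rho_j+\gamma R$ for all $j$. Lemma~\ref{lem:trace} and $\theta<2$ give the claim.
\end{proof}

\subsection{Update Time Analysis and Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Keep one tree for each $R=2^ir_{\min}/2$ with $0\le i\le\lceil\log_2\Delta\rceil+1$. After each update, output the cheapest cover offered by a node with an empty residual.

Let $\rho$ be the largest radius in an optimal solution. Some $R$ lies in $[\rho,2\rho]$, and for this $R$ we have $4\gamma R\le8\gamma\OPT$. By Lemma~\ref{lem:correct}, $\gamma=\eps/8$ gives the ratio $\theta+\eps$ for $k$-center. Likewise, $\gamma=\eps/(8k)$ gives it for $k$-sum-of-radii.

Let $\tau_h$ be the worst-case time of an update at a node of depth $kT-h$, including all work below it. An epoch that starts at size $u$ computes one set $Q$, creates at most $kq$ children, and sends $O(u)$ updates to each of them. It lasts $\Omega(u)$ updates. An immediate rebuild does the same work with $u\le20$. Each child in use receives at most one further update per update. With $\tau_{-1}=0$, we get
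\[
\tau_h\le O(kq)\cdot\big(\tau_{h-1}+2^{O(1/\gamma^3)}d\log^2n\big).
\]
Hence $\tau_{kT}\le(2k)^{O(k/\gamma^4)}d\log^2n$. Scanning the nodes in use for the output fits in the same bound, and there are $O(\log\Delta)$ trees.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:stream}]
Use the same scales and $\gamma=\eps/8$. For each $R$, keep a list of labels, initially only the empty one. When a point $y$ arrives, consider each label whose regions all miss $y$. Replace it by the at most $k$ labels obtained by appending $y$ to one of its traces, and discard those in which the result is not a trace.

The regions of every listed label cover all points so far. The labels are leaves of a $k$-ary tree of depth at most $kT$. So there are at most $k^{kT}$ of them, with at most $kT$ points each.

Fix an optimal cover of the whole stream, with radii $\rho_j\le R$. Appending each point to the trace of a ball that contains it shows that some label with all $r(S_j)\le\rho_j$ survives. Lemma~\ref{lem:trace} gives the ratio as before. We also store the first $k+1$ distinct points, to handle $|P|\le k$.
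\end{proof}

\section{Algorithm with Update Time Polynomial in $k$}\label{sec:poly}

Fix $R>0$ and $\gamma\in(0,1]$, and set
\[
\beta=\frac{3\ln(4k)}{(\gamma R)^2},\qquad
\mu=\frac{e^{-\beta R^2}}{2k},\qquad
\eta=\frac\mu{32k},\qquad
m=\lceil1+3/\gamma^2\rceil .
\]
Given a nonempty set $U$, pad it to $X$ and compute $Q$ by Lemma~\ref{lem:kernel}. The \emph{pivot} of $U$ is a point $v$ that maximizes $F_Q$ among all averages of $m$ elements of $Q$, with repetitions. Since $1/\eta=(2k)^{O(1/\gamma^2)}$, the pivot is found in time $(2k)^{O(1/\gamma^4)}\,|U|\,d\log^2(2|U|)$.

\begin{lemma}\label{lem:pivot}
Suppose that at most $k$ balls of radius $R$ cover all but at most $\eta|U|$ points of $U$. Then one of them is contained in $B(v,(2+\gamma)R)$.
\end{lemma}

\begin{proof}
Let $M=\max_zF_X(z)$ and $M_Q=\max_zF_Q(z)$. The uncovered points form at most a $2\eta$ fraction of $X$. So one ball holds at least a $1/(2k)$ fraction, and its center shows that $M\ge\mu$. Consequently
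\[
M_Q\ge M-\eta\ge M/2\ge\mu/2\ge(4k)^{-m}.
\]

We first bound $F_X(v)$ from below. Let $v^*$ maximize $F_Q$, and give each $x\in Q$ the weight $\lambda_x=K(x,v^*)/(|Q|M_Q)$. These weights sum to $1$. The gradient of $F_Q$ vanishes at $v^*$, so $v^*=\sum_x\lambda_xx$. Put $\sigma^2=\sum_x\lambda_x\norm{x-v^*}^2$. Jensen's inequality gives, for every $z$,
\begin{align*}
F_Q(z)/M_Q&=\sum_x\lambda_x\,e^{-\beta\norm{z-v^*}^2+2\beta\ip{x-v^*}{z-v^*}}\ge e^{-\beta\norm{z-v^*}^2},\\
1/M_Q&=\sum_x\lambda_x\,e^{\beta\norm{x-v^*}^2}\ge e^{\beta\sigma^2}.
\end{align*}
By (F2), one of the averages $z$ has $\norm{z-v^*}^2\le\sigma^2/m$. Hence $F_Q(v)\ge M_Q^{1+1/m}\ge M/(8k)$, and so $F_X(v)\ge M/(8k)-\eta$.

Now suppose that every center is farther than $(1+\gamma)R$ from $v$. Let $v_j$ be the projection of $v$ onto the $j$-th ball. Every $x$ in that ball satisfies $\norm{x-v}^2\ge\norm{x-v_j}^2+\gamma^2R^2$. Thus $K(x,v)\le(4k)^{-3}K(x,v_j)$. Summing over $X$ gives
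\[
F_X(v)\le2\eta+(4k)^{-3}\sum_jF_X(v_j)\le2\eta+\frac M{64k}.
\]
The two bounds imply $7M/(64k)\le3\eta=6\mu/(64k)$, contradicting $M\ge\mu$. So some center is within $(1+\gamma)R$ of $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $\gamma=\eps/4$. For each $R=(1+\gamma)^ir_{\min}/2$, up to the first one above $r_{\max}$, maintain
\[
U_1=P,\qquad U_{i+1}=U_i\setminus B(v_i,(2+\gamma)R)\quad(i\in[k]).
\]
Here $v_i$ is the pivot of a snapshot $U_i^0$ of $U_i$. If the snapshot is empty, there is no $i$-th ball. Let $t_i$ count the updates to $U_i$ since the snapshot. When $t_i>\eta|U_i^0|$ for some $i$, take the least such $i$ and recompute levels $i,\dots,k$ with new snapshots. Output the balls for the least $R$ with $U_{k+1}=\emptyset$.

Suppose that $R\ge\OPT$, and fix a cover of the current $P$ by $k$ balls of radius $R$. Let $i\le k$ and $U_i\ne\emptyset$, so that also $U_i^0\ne\emptyset$. The balls that meet $U_i$ cover all but at most $\eta|U_i^0|$ points of $U_i^0$. By Lemma~\ref{lem:pivot}, one of these balls misses $U_{i+1}$. So the number of balls meeting $U_i$ falls at each level until it is zero, and $U_{k+1}=\emptyset$. The ratio is at most $(2+\gamma)(1+\gamma)\le2+\eps$.

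A recomputation at level $i$ finds at most $k$ pivots, of sets of size at most $|U_i^0|+t_i\le2t_i/\eta$. Charge it to the $t_i$ updates. Each update is charged at most once per level and scale, which gives the stated time.
\end{proof}

\paragraph{Other metrics.}
Suppose that the square root of a metric embeds isometrically in Hilbert space, as it does for the $\ell_1$, Hamming and Jaccard metrics. Run the algorithm on the square roots of the distances. Each cluster $U_i\setminus U_{i+1}$ then has diameter at most $(4+2\eps)^2\OPT$ in the original metric. Taking any member as its center gives a deterministic $(16+O(\eps))$-approximation.

\section{Lower Bounds}

\subsection{The Hard Configuration}

Both lower bounds use a discrete version of the extremal case of Lemma~\ref{lem:helix}.

\begin{lemma}\label{lem:hard}
Let $m\ge1$ and let $u_1,\dots,u_m$ be orthonormal. There are a number $\theta_m\ge\theta-O(1/m^2)$, a point $c$, and points $z_i=p_i+h_i$ for $0\le i\le m$, all with coefficients in the $u_j$ that depend only on $m$, such that:
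\begin{enumerate}
\item $p_i$ is a combination of $u_1,\dots,u_i$ with positive coefficients, $h_i$ is a combination of $u_{i+1},\dots,u_m$ with negative coefficients, $\norm{h_i}\le1$ and $\norm c\le1$;
\item $\norm{p_i-c}^2+\norm{h_i}^2=1$ for every $i$;
\item every ball containing $z_0,\dots,z_m$ has radius at least $\theta_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
r_i=e^{(i/m-1)/2},\qquad \tau=\sqrt{m\tanh\tfrac1{4m}},\qquad \theta_m=\frac{r_0}{1-\tau}.
\]
We have $0.49<\tau<1/2$ and $\tau=1/2-O(1/m^2)$. Hence $1<\theta_m<2r_0=\theta$ and $\theta_m=\theta-O(1/m^2)$. Define
\[
\ell_j=\sqrt{r_j^2-r_{j-1}^2},\qquad a_j=\frac{\theta_m}{r_j+r_{j-1}},\qquad
c_i=\sum_{j\le i}\ell_ju_j,\qquad f=\sum_{j=1}^ma_j\ell_ju_j,\qquad c=c_m .
\]
Since $1>a_1>\dots>a_m>0$, the point $f$ is a convex combination of $c_0,\dots,c_m$.

We claim that $\norm{f-c_i}=\theta_m-r_i$ for all $i$. For $i=0$,
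\[
\norm f^2=\theta_m^2\sum_j\frac{r_j-r_{j-1}}{r_j+r_{j-1}}=\theta_m^2\tau^2=(\theta_m-r_0)^2 .
\]
The other cases follow by induction from
\[
\norm{f-c_j}^2-\norm{f-c_{j-1}}^2=\ell_j^2(1-2a_j)=(\theta_m-r_j)^2-(\theta_m-r_{j-1})^2 .
\]

Put
\[
z_i=c_i+\frac{r_i}{\theta_m-r_i}(c_i-f).
\]
Let $p_i$ be its projection on the span of $u_1,\dots,u_i$, and let $h_i=z_i-p_i$. The signs in item 1 follow from $0<a_j<1$. We also have
\[
\norm{p_i-c_i}^2+\norm{h_i}^2=r_i^2\qquad\text{and}\qquad\norm{c-c_i}^2=1-r_i^2 .
\]
Since $c-c_i$ is orthogonal to $p_i-c_i$, these give item 2 and the norm bounds.

Finally, $z_i-f$ is a positive multiple of $c_i-f$ and has length $\theta_m$. So $f$ is a convex combination of the $z_i$, and~\eqref{eq:var} gives item 3.
\end{proof}

For example, $\theta_2>1.209$ already exceeds $(1+\sqrt2)/2$. From now on, fix $m=O(1/\sqrt\eps)$ with $\theta_m\ge\theta-\eps/2$.

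It suffices to treat $k=1$. For larger $k$, first insert $k-1$ points of norm $100$ along new orthogonal directions. In any solution of cost below $2$, each of them needs its own ball. Their distances to the other points depend only on the norms of those points, which the constructions below do not hide.

\subsection{Lower Bound Against Oblivious Adversaries}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Take a complete $b$-ary tree of depth $m$, where $b\ge2$. Give each non-root node $v$ its own unit vector $u_v$. For a node $v$ of depth $i$, let $p_v$ be the point $p_i$ of Lemma~\ref{lem:hard}, with $u_1,\dots,u_i$ replaced by the vectors on the path to $v$.

The \emph{batch} $A_v$ consists of $b^{m-i}$ points $p_v+\norm{h_i}w$, each with its own unit vector $w$. All the vectors $u_v$ and $w$ are mutually orthogonal. The \emph{plain instance} traverses the tree depth first. It inserts $A_v$ on entering $v$ and deletes $A_v$ on leaving $v$. There are $2(m+1)b^m$ updates, and at most $2b^m$ points are active at any time.

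Consider the moment when the batch of a leaf has just been inserted. The active points are the batches on the path to that leaf. By item 2 of Lemma~\ref{lem:hard}, they all lie at distance $1$ from the point $c$ of that path. So $\OPT\le1$.

The \emph{planted instance} chooses a uniformly random leaf $L$. For each proper ancestor $v$ of $L$, say of depth $i$, it replaces a uniformly random point of $A_v$ by $z_i$, formed with the vectors on the path to $L$. The batch $A_L$ is already $\{z_m\}$. So $\OPT\ge\theta_m$ when $L$ is visited. In both instances, item 1 shows that distinct points have positive distances, and these come from a finite set that depends only on $m$.

Planting preserves norms, and it replaces $\norm{h_i}w$ by $h_i$. The vector $h_i$ involves only the vectors of nodes on the path to $L$ below $v$. So a distance can differ between the two instances only if it is between points $x\in A_v$ and $y\in A_{v'}$, in some order, such that
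\begin{itemize}
\item $x$ is the replaced point of $A_v$, and
\item $v'$ and $L$ lie in the subtree of the same child of $v$.
\end{itemize}
For a fixed pair, with $v$ of depth $i$, this has probability at most $b^{-(i+1)}b^{-(m-i)}=b^{-(m+1)}$.

Run the algorithm on both instances with the same random bits. Suppose it makes $N$ queries in expectation on the plain instance. Those queries are independent of the planting, so the two runs differ with probability at most $N/b^{m+1}$.

At the visit of $L$, the estimate is at least $\theta_m$ with probability at least $2/3$ on the planted instance. On the plain instance this has probability at most $1/3$, because $\theta-\eps<\theta_m$. Hence $N\ge b^{m+1}/3$. This is $b/(6(m+1))$ queries per update, which is $n^{\Omega(\sqrt\eps)}$ for $n=2b^m+k$ and large $b$.
\end{proof}

\subsection{Lower Bound for Streaming Algorithms}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:stream}]
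Split the coordinates into $m$ blocks of size $D=\Omega(d/m)$. A \emph{random vector of block $j$} has independent uniform entries $\pm1/\sqrt D$ in that block and zeros elsewhere. Let $u_j$ be a random vector of block $j$, independently for each $j$. These vectors are orthonormal, so Lemma~\ref{lem:hard} applies. Put
\[
\xi=\eps/4,\qquad N=\big\lfloor e^{\xi^2D/2}/(24m^2)\big\rfloor .
\]

The stream consists of batches $0,\dots,m-1$, followed by the point $z_m$. Batch $i$ has $N$ points $p_i+h_i(w)$. Here $w=(w_{i+1},\dots,w_m)$ is a tuple of fresh random vectors of the blocks $i+1,\dots,m$, and $h_i(w)$ is $h_i$ with each $u_j$ replaced by $w_j$. To \emph{plant} batch $i$ means to replace a uniformly random one of its tuples by $(u_{i+1},\dots,u_m)$. Let $W_i$ be the distribution in which exactly the batches $i,\dots,m-1$ are planted.

Under $W_0$ the stream contains all the $z_i$, so $\OPT\ge\theta_m$. Under $W_m$ nothing is planted. By Hoeffding's inequality, with probability at least $1-2m^2Ne^{-\xi^2D/2}\ge11/12$, every tuple has $|\ip{w_j}{u_j}|\le\xi$ for all $j$. In that case Cauchy--Schwarz gives $|\ip{h_i(w)}c|\le\xi$. By item 2 of Lemma~\ref{lem:hard},
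\[
\norm{p_i+h_i(w)-c}^2=1-2\ip{h_i(w)}c\le(1+\xi)^2 ,
\]
and so $\OPT\le1+\xi$. Since $(\theta-\eps)(1+\xi)<\theta_m$, the algorithm distinguishes $W_0$ from $W_m$ with advantage at least $1/3-1/12=1/4$.

Suppose the algorithm uses $s$ bits, and compare $W_i$ with $W_{i+1}$. Condition on its random bits, on $u_1,\dots,u_i$, and on the batches before $i$. Those batches are unplanted, so they are independent of $u_{>i}=(u_{i+1},\dots,u_m)$. The memory state $\sigma$ after batch $i$ is now a function of the $N$ independent tuples $w^1,\dots,w^N$ of that batch.

Under $W_{i+1}$, the tuple $u_{>i}$ is independent of $\sigma$. Under $W_i$, we may instead generate it as $w^J$ for a uniformly random index $J$. Given $u_{>i}$, the rest of the stream is generated in the same way in both cases. By independence of the tuples, the mutual informations satisfy
\[
\frac1N\sum_{j=1}^NI(\sigma;w^j)\le\frac{H(\sigma)}N\le\frac sN .
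\]
By Pinsker's inequality and convexity, the two distributions of $(\sigma,u_{>i})$ have total variation distance at most $\sqrt{s/N}$. The same then holds for the outputs.

Summing over $i$ gives $m\sqrt{s/N}\ge1/4$. Hence $s\ge N/(16m^2)=\exp(\Omega(\eps^{5/2}d))$ for large $d$. The block coordinates take $O_m(1)$ values, scaled by $1/\sqrt D$, so these streams have aspect ratio $O_m(\sqrt d)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AS15} P.~K. Agarwal and R.~Sharathkumar. Streaming algorithms for extent problems in high dimensions. SODA 2010; \emph{Algorithmica}, 2015.
\bibitem{BHI02} M.~B\u{a}doiu, S.~Har-Peled and P.~Indyk. Approximate clustering via core-sets. STOC 2002.
\bibitem{BGG25} K.~Banihashem, J.~Giliberti, S.~Goudarzi, M.~Hajiaghayi, P.~Jabbarzade and M.~Monemizadeh. Dynamic diameter in high-dimensions against adaptive adversary and beyond. 2025.
\bibitem{BEF23} M.~Bateni, H.~Esfandiari, H.~Fichtenberger, M.~Henzinger, R.~Jayaram, V.~Mirrokni and A.~Wiese. Optimal fully dynamic $k$-center clustering for adaptive and oblivious adversaries. SODA 2023; arXiv:2303.11843.
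\bibitem{BCF25} S.~Bhattacharya, M.~Costa, E.~Farokhnejad, S.~Lattanzi and N.~Parotsidis. Almost optimal fully dynamic $k$-center clustering with recourse. ICML 2025; arXiv:2410.11470.
\bibitem{CGS18} T-H.~H. Chan, A.~Guerqin and M.~Sozio. Fully dynamic $k$-center clustering. WWW 2018.
\bibitem{CP14} T.~M. Chan and V.~Pathak. Streaming and dynamic algorithms for minimum enclosing balls in high dimensions. WADS 2011; \emph{Computational Geometry}, 2014.
\bibitem{FG88} T.~Feder and D.~Greene. Optimal algorithms for approximate clustering. STOC 1988.
\bibitem{Gon85} T.~F. Gonzalez. Clustering to minimize the maximum intercluster distance. \emph{Theoretical Computer Science}, 1985.
\bibitem{GHL21} G.~Goranci, M.~Henzinger, D.~Leniowski, C.~Schulz and A.~Svozil. Fully dynamic $k$-center clustering in low dimensional metrics. ALENEX 2021.
\bibitem{GS26} M.~Grilnberger and A.~Skarlatos. Adaptive fully dynamic $k$-center clustering with (near-)optimal worst-case guarantees. arXiv:2604.01726, 2026.
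\bibitem{KL19} Z.~Karnin and E.~Liberty. Discrepancy, coresets, and sketches in machine learning. COLT 2019.
\bibitem{KA15} S.-S. Kim and H.-K. Ahn. An improved data stream algorithm for clustering. \emph{Computational Geometry}, 2015.
\bibitem{Kir34} M.~D. Kirszbraun. \"Uber die zusammenziehende und Lipschitzsche Transformationen. \emph{Fundamenta Mathematicae}, 1934.
\bibitem{LLM21} J.~C.~H. Lee, J.~Li, C.~Musco, J.~M. Phillips and W.~M. Tai. Finding an approximate mode of a kernel density estimate. ESA 2021.
\bibitem{Ove83} M.~H. Overmars. \emph{The Design of Dynamic Data Structures}. Springer, 1983.
\bibitem{Phi13} J.~M. Phillips. $\eps$-samples for kernels. SODA 2013.
\end{thebibliography}

\end{document}
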